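\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{nota}[thm]{}
\newtheorem{constr}[thm]{Construction}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\BM}{H^{\rm BM}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\conn}{\operatorname{conn}}
\newcommand{\Mgt}{M_g^{\rm tr}}
\newcommand{\Agt}{A_g^{\rm tr}}

\begin{document}

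\title{On the connectivity of the tropical moduli spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the integral topology of the links of the moduli spaces of tropical abelian varieties and of tropical curves. We show that the connectivity of the link of $\Agt$ is at most $3\log_2 g+O(1)$, and that it equals $(\log g)^{1+o(1)}$ for almost all $g$. For large $g$, the second homotopy group is non-zero exactly when $g=\varphi(q)$ for a prime power $q$. For $g=p-1$ we compute its $p$-part from the class group of the $p$-th cyclotomic field. Finally we show that the connectivity of the link of $\Mgt$ tends to infinity on a set of genera of density one, but is at most $5$ for infinitely many genera.
\end{abstract}

\maketitle

\section{Introduction}

\begin{nota}{\emph{The problem}}

Brannetti, Melo and Viviani constructed in \cite{BMV} the moduli space $\Mgt$ of tropical curves and the moduli space $\Agt$ of principally polarized tropical abelian varieties, and they asked for a description of their topology (\cite[Sec.~7(2)]{BMV}). Both spaces are cones, so the question concerns their links, which we denote by $\Delta_g$ and $L_g$. These links are also the boundary complexes of the classical moduli spaces $\mathcal M_g$ and $\mathcal A_g$.

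Much has been learned with rational coefficients. The rational homology of $\Delta_g$ and of $L_g$ computes the top weight cohomology of $\mathcal M_g$ and of $\mathcal A_g$ (see \cite{CGP1}, \cite{BBCMMW}), and many non-zero classes are known (see also \cite{BCGP}). In both cases the reduced rational homology vanishes in all degrees smaller than $g-1$.

Less is known about the spaces themselves. Allcock, Corey and Payne proved in \cite{ACP} that $\Delta_g$ is simply connected, and they found torsion in the homology of $\Delta_4$. Contractible subcomplexes of $\Delta_g$ and $L_g$ are studied in \cite{CGP2} and \cite{Yun}. In view of the rational picture, it is natural to ask whether $L_g$ and $\Delta_g$ become highly connected as $g$ grows, and at what rate. This is the question that we address.
\end{nota}

\begin{nota}{\emph{The results}}

The answer depends on the arithmetic of $g$. Write $\conn(X)$ for the largest $k$ such that $X$ is $k$-connected, and $\varphi$ for Euler's function. For a prime $p$, let $r_p(g)$ be the least number of terms needed to write $g$ as a sum of numbers of the form $\varphi(p^j)$ with $j\geq 0$. Set $r(g):=\min_p r_p(g)$. Our main result (see Theorem \ref{main}) is that there is an absolute constant $C$ such that
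$$r(g)\leq \conn(L_g)\leq 3\,r(g-5)+C \qquad \text{for all } g\geq 5.$$
The analogous bounds hold at each prime separately. It follows that $\conn(L_g)\leq 3\log_2 g+C$, and that
$$\conn(L_g)=(\log g)^{1+o(1)}$$
on a set of integers $g$ of density one. Moreover, for large $g$, the homology of $L_g$ has $p$-torsion for every prime $p\leq g-4$ (see Corollary \ref{main-cor}).

The connectivity does not tend to infinity. For large $g$, we have $\pi_2(L_g)\neq 0$ if and only if $g=\varphi(q)$ for some prime power $q$. In this case $\pi_2(L_g)$ is a finite group which needs at least $g^{g/4-o(g)}$ generators. For a prime $p\geq 5$ we obtain the exact formula
$$\pi_2(L_{p-1})\otimes \Z_{(p)}\cong (\Z/p)^{f(p)},$$
where $f(p)$ is the number of free Galois orbits in the class group of $\Q(\zeta_p)$ (see Theorem \ref{pi2} and Corollary \ref{pi2-cor}).

For tropical curves we prove that $\conn(\Delta_g)\geq (\log g)^{1-o(1)}$ on a set of density one (see Theorem \ref{curves-low}). On the other hand, $H_6(\Delta_{p+1};\Z)$ contains $(\Z/p)^{\lfloor (p-5)/6\rfloor}$ for every prime $p\geq 11$ (see Theorem \ref{curves-tors}).

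The lower bounds combine a fixed point argument in the style of Smith theory with the theorem of Borel and Serre \cite{BS}. Cyclotomic class groups are known to occur in the cohomology of $\GL_g(\Z)$ above the virtual cohomological dimension (see \cite{Ash}, \cite[Chap.~X]{Bro}); here they occur in degree two. For the upper bound we multiply these classes in a Hopf algebra. With rational coefficients such a Hopf algebra was found by Ash--Miller--Patzt \cite{AMP} and by Brown--Chan--Galatius--Payne \cite{BCGP}. We give a construction on the coarse spaces that works over every field.

These results fall short of a full answer to the question of \cite{BMV}. We do not determine the homotopy types, we have no upper bound of logarithmic size for $\conn(\Delta_g)$ in general, and we obtain no new rational cohomology of $\mathcal M_g$ or $\mathcal A_g$.
\end{nota}

\begin{nota}{\emph{Outline of the paper}}

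Section 2 contains the topological and arithmetic preliminaries. In section 3 we prove the lower bound for $\conn(L_g)$. In section 4 we study $\pi_2(L_g)$. In section 5 we construct the Hopf algebra and prove the upper bound. Section 6 deals with tropical curves, and section 7 lists some open questions.
\end{nota}

\section{Preliminaries}

We write $\BM_*$ for Borel--Moore homology. Coefficients are integral unless otherwise stated, and $M_{(p)}:=M\otimes\Z_{(p)}$.

\subsection{The link of $\Agt$}

Let $\Omega_g$ be the cone of positive definite quadratic forms on $\R^g$, and let $\Omega_g^{\rm rt}$ be the cone of positive semi-definite forms with rational null space. We give $\Agt=\Omega_g^{\rm rt}/\GL_g(\Z)$ the topology obtained by gluing the closed Voronoi cones (see \cite{Cha}, \cite[Sec.~2]{BBCMMW}). It is the cone over a finite complex $L_g$, with $L_0=\emptyset$. It contains $A_{g-1}^{\rm tr}$ as a closed subspace. The complement
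$$X_g:=\Omega_g/\GL_g(\Z)$$
is the space of isometry classes of Euclidean lattices of rank $g$. For a commutative ring $R$ we set
$$\HH_{g,k}(R):=\BM_k(X_g;R),\qquad \LL_{g,k}(R):=\BM_k(\Agt;R)=\widetilde H_{k-1}(L_g;R).$$
We call $g$ the \emph{rank} and $k$ the \emph{degree}. We denote by $\HH(R)$ and $\LL(R)$ the direct sums over all $g,k\geq 0$.

The orthogonal sum $X_g\times X_{g'}\to X_{g+g'}$ is proper, by Mahler's compactness criterion. It makes $\HH(R)$ an algebra, which is graded commutative with respect to the degree. Let $\epsilon\in\HH_{1,1}(R)$ be the fundamental class of $X_1=\R_{>0}$. The second part of the next lemma is the inflation construction of \cite{BBCMMW}.

\begin{lemma}\label{basic}
\noindent
\begin{enumerate}[(i)]
\item $L_g$ is simply connected for $g\geq 1$. The spaces $L_1$ and $L_2$ are contractible.
\item The restriction $\LL(R)\to\HH(R)$ is injective, and it induces an isomorphism $\LL(R)\cong\HH(R)/\epsilon\HH(R)$.
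\end{enumerate}
\end{lemma}
\begin{proof}
The space $L_1$ is a point, and $L_2$ is the quotient of a triangle by $S_3$. For $g\geq 2$, the link of the convex cone $\Omega_g^{\rm rt}$ is a contractible complex. The group $\GL_g(\Z)$ is generated by elementary and diagonal matrices, each of which fixes a form of rank one. By Armstrong's theorem \cite{Arm}, the quotient of a simply connected simplicial complex by a group generated by elements with fixed points is simply connected. This proves (i).

For (ii), consider the exact sequence
$$\cdots\to\LL_{g,k}\to\HH_{g,k}\stackrel{\partial}{\to}\LL_{g-1,k-1}\to\LL_{g,k-1}\to\cdots$$
and the proper map $A_{g-1}^{\rm tr}\times\R_{\geq 0}\to\Agt$ given by $(Q,t)\mapsto Q\oplus t$. If $z$ is a cycle on $A_{g-1}^{\rm tr}$, the image of $z\times\R_{\geq0}$ has boundary $\pm z$, and it restricts to $\pm\epsilon z$ on $X_g$. Hence $\partial$ is split surjective and $\HH=\LL\oplus\epsilon\LL$. By (i), $\HH$ vanishes in rank $2$. Therefore $\epsilon^2=0$ and $\epsilon\HH=\epsilon\LL$.
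\end{proof}

From now on we regard $\LL(R)$ as an algebra by means of Lemma \ref{basic}(ii).

\subsection{Quotients by finite groups}\label{quot}

Let $G$ be a finite group acting on a pair $(\overline Y,\partial Y)$ of finite simplicial complexes, and put $Y=\overline Y\setminus\partial Y$. After subdividing, we may assume that the stabilizer $G_\sigma$ of each simplex $\sigma$ fixes it pointwise. The complex $C_*(Y):=C_*(\overline Y,\partial Y)$ computes $\BM_*(Y)$, and its coinvariants compute $\BM_*(Y/G)$.

Fix a prime $p$. There is a spectral sequence (see \cite[Chap.~VII]{Bro})
\begin{equation}\label{ss}
E^1_{i,j}=H_j(G;C_i(Y))_{(p)}=\bigoplus_{\sigma}H_j(G_\sigma)_{(p)}\ \Longrightarrow\ H_{i+j}(G;C_*(Y))_{(p)},
\end{equation}
where $\sigma$ runs over the orbits of open $i$-simplices of $Y$. Its bottom row gives $E^2_{i,0}=\BM_i(Y/G)_{(p)}$.

\begin{prop}\label{smith}
Let $r\leq d$ be integers. Assume that $\BM_i(Y)=0$ for $i<d$, and that $\BM_i(Y^P)=0$ for $i<r$ and for every $p$-subgroup $P\subset G$. Then:
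\begin{enumerate}[(i)]
\item $\BM_k(Y/G)_{(p)}=0$ for $k\leq\min\{r+1,d-1\}$;
\item if $r+2<d$, then $\BM_{r+2}(Y/G)_{(p)}\cong E^2_{r,1}$.
\end{enumerate}
\end{prop}
\begin{proof}
We claim that $E^2_{i,j}=0$ for $i<r$ and all $j$. Let $S$ be a Sylow $p$-subgroup of $G$. By transfer, each row of $E^1$ is a direct summand of the corresponding row for $S$. So, in order to prove the claim, we may assume that $G=S$.

For a subgroup $P\subset S$, let $Y_P$ be the set of points whose stabilizer is exactly $P$, and let $W=N_S(P)/P$. Filter $C_*(Y)$ by the order of the stabilizers. This induces a filtration of the $j$-th row, whose graded pieces are sums of complexes of the form
\begin{equation}\label{piece}
C_*(Y_P)\otimes_{\Z[W]}H_j(P)_{(p)}.
\end{equation}
The family of fixed loci of subgroups of $S$ is closed under intersection. By Mayer--Vietoris, any union of such loci has no Borel--Moore homology in degrees $<r$. The same then holds for $Y_P=Y^P\setminus\bigcup_{P'\supsetneq P}Y^{P'}$. So $C_*(Y_P)$ is a bounded complex of free $\Z[W]$-modules which is exact, and hence split exact, in degrees $<r$. Therefore (\ref{piece}) is exact in these degrees, and the claim follows.

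The abutment of (\ref{ss}) vanishes in degrees $<d$. If $k\leq r+1$, then by the claim no non-zero differential leaves $E^2_{k,0}$, which gives (i). The only differential that can affect $E^2_{r+2,0}$ or $E^2_{r,1}$ is $d^2:E^2_{r+2,0}\to E^2_{r,1}$, which gives (ii).
\end{proof}

\subsection{Sums of prime powers}

\begin{defi}
For an integer $n\geq0$ and a prime $p$, let $r_p(n)$ be the least number of terms in an expression $n=\sum_i\varphi(p^{j_i})$. Let $s_p(n)$ be the least number of terms in an expression $n=\sum_i\pm p^{j_i}$. In both cases $j_i\geq0$. We set $r(n):=\min_p r_p(n)$ and $s(n):=\min_p s_p(n)$.
\end{defi}

Since $\varphi(p^j)$ divides $\varphi(p^{j+1})$, the minimum $r_p(n)$ is attained by the greedy expansion
\begin{equation}\label{greedy}
n=\sum_{j\geq0}a_j\varphi(p^j),\qquad 0\leq a_j<p,\qquad \sum_{j<i}a_j\varphi(p^j)<\varphi(p^i)\ \text{ for all } i.
\end{equation}
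In particular $r(n)\leq r_2(n)\leq\log_2(n+1)$. Note also that $s(n)\leq 2r(n)$.

\begin{lemma}\label{count}
Let $\psi(n)\to\infty$. The integers $n$ such that
$$s(n)\geq\frac{\log n}{\psi(n)\log\log n}$$
have density one.
\end{lemma}
\begin{proof}
It is enough to show that, if $2\leq k=o(\log x/\log\log x)$, then only $o(x)$ integers $1\leq n\leq x$ satisfy $s(n)\leq k$.

Consider a shortest expression of such an $n$ as a signed sum of powers of $p$. Each exponent occurs at most $p-1$ times. Let $i$ be minimal with $p^i>x$. The terms with exponent at least $i$ add up to a multiple of $p^i$ of absolute value less than $2p^i$. By minimality, they consist of at most one term $\pm p^i$. So each prime $p$ accounts for at most $(2\log_2x+5)^k=x^{o(1)}$ values of $n$. The primes $p\leq2\sqrt x$ therefore contribute $o(x)$.

Suppose that $p>2\sqrt x$ and that $x$ is large, so that $p>2k$. If $J$ is the largest exponent, then $n\geq p^J/2$, and hence $J\leq1$. Thus $n=mp+a$ with $0\leq m\leq k$ and $|a|\leq k$. The number of such $n\leq x$ is at most
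$$k+(2k+1)\sum_{m=1}^k\pi(2x/m)=O\left(\frac{xk\log k}{\log x}\right)=o(x).\qedhere$$
\end{proof}

\section{Vanishing in low degree}

\subsection{Fixed loci of $p$-groups}\label{level}

Let $\Gamma'$ be the kernel of $\GL_g(\Z)\to\GL_g(\Z/3)$, which is torsion-free. We apply \ref{quot} to
$$Y=\Omega_g/\Gamma',\qquad G=\GL_g(\Z)/\Gamma',\qquad Y/G=X_g.$$
The required triangulation is obtained by subdividing the Voronoi cones. The stabilizer in $G$ of a point of $Y$ is isomorphic to the automorphism group of the corresponding lattice.

We need the following theorem of Borel and Serre (\cite[Sec.~11.4]{BS}).

\begin{fact}\label{BS}
Let $H$ be a connected reductive group over $\Q$, and let $K\subset H(\R)$ be a maximal compact subgroup. A torsion-free arithmetic subgroup of $H$ has cohomological dimension $\dim H(\R)/K-\rho$, where $\rho$ is the dimension of a maximal $\Q$-split torus of $H$.
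\end{fact}

\begin{lemma}\label{fixed}
We have $\BM_i(Y)=0$ for $i<g$. For every $p$-subgroup $P\subset G$, we have $\BM_i(Y^P)=0$ for $i<r_p(g)$.
\end{lemma}
\begin{proof}
Each component of $Y^P$ has the form $\Omega_g^{\widetilde P}/\Gamma''$. Here $\widetilde P\subset\GL_g(\Z)$ is a finite subgroup mapping isomorphically onto $P$, and $\Gamma''$ is its centralizer in $\Gamma'$. Decompose $\Q^g=\bigoplus V_i^{m_i}$ into pairwise non-isomorphic irreducible representations of $\widetilde P$, and let $D_i$ be the endomorphism algebra of $V_i$. The centralizer of $\widetilde P$ in $\GL_g$ is $H=\prod\GL_{m_i}(D_i)$. We have $\Omega_g^{\widetilde P}\cong H(\R)/K$ and $\rho=\sum m_i$.

The component is an aspherical manifold. By Fact \ref{BS} and Poincar\'e duality with coefficients in the orientation sheaf, its Borel--Moore homology vanishes in degrees $<\sum m_i$.

If $P$ is trivial, then $\sum m_i=g$. In general, an irreducible rational representation of a $p$-group has dimension $\varphi(p^j)$ for some $j\geq0$. Indeed, the degree and the Schur index of a complex irreducible character are powers of $p$. If the character is non-trivial, its field of values lies between $\Q(\zeta_p)$ and some $\Q(\zeta_{p^m})$. Hence $\sum m_i\geq r_p(g)$.
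\end{proof}

\subsection{The lower bound}

\begin{thm}\label{lower}
We have $\widetilde H_i(L_g)_{(p)}=0$ for $i\leq\min\{r_p(g),g-2\}$. If $g\geq4$, then $L_g$ is $r(g)$-connected.
\end{thm}
\begin{proof}
By Proposition \ref{smith}(i) and Lemma \ref{fixed}, the group $\HH_{g,k}(\Z)_{(p)}$ vanishes for $k\leq\min\{r_p(g)+1,g-1\}$. It contains $\widetilde H_{k-1}(L_g)_{(p)}$ by Lemma \ref{basic}(ii). This is the first assertion.

If $g\geq4$, then $r(g)\leq r_2(g)\leq g-2$. The second assertion now follows from Lemma \ref{basic}(i) and the Hurewicz theorem.
\end{proof}

\section{Ideal classes and the second homotopy group}

\subsection{Generic ideal classes}

Let $q>2$ be a power of a prime $p$. Put $K=\Q(\zeta_q)$, $\OO=\Z[\zeta_q]$ and $n=\varphi(q)$. Let $h=h^+h^-$ be the class number of $K$, where $h^+$ is the class number of the maximal real subfield $K^+$.

\begin{defi}
A class in $\Cl(K)$ is \emph{generic} if its stabilizer in ${\rm Gal}(K/\Q)$ is trivial. We denote by $f(q)$ the number of Galois orbits of generic classes.
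\end{defi}

\begin{lemma}\label{many}
As $q\to\infty$ through prime powers, $f(q)\sim h/n\geq q^{n/4-o(n)}$.
\end{lemma}
\begin{proof}
We have $h^-=q^{n/4+o(n)}$ by \cite[Thm.~4.20]{Was}. A class that is not generic is fixed by an element $\tau$ of prime order $\ell$. Let $F$ be the fixed field of $\tau$, and let $t$ be the number of places of $F$ that ramify in $K$. Chevalley's ambiguous class number formula (\cite[Chap.~13, Lemma 4.1]{Lan}) gives
$$|\Cl(K)^\tau|\leq h(F)\,\ell^{t-1}.$$
Exactly one finite place ramifies. So, if $F=K^+$, then $|\Cl(K)^\tau|\leq2^{n/2}h^+$.

Otherwise $F$ is imaginary and $t=1$. Write $h(F)=h(F^+)h^-(F)$. The extension $K^+/F^+$ is totally ramified at $p$, so $h(F^+)$ divides $h^+$. The analytic class number formula (\cite[Thm.~4.17]{Was}) gives $h^-(F)\leq4q\prod_\chi|B_{1,\chi}|$, where $\chi$ runs over the odd characters of $F$. There are at most $n/4$ of these, and $|B_{1,\chi}|=O(\sqrt q\log q)$. Hence $|\Cl(K)^\tau|\leq q^{n/8+o(n)}h^+$.

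Summing over $\tau$, we find that only $o(h)$ classes are not generic.
\end{proof}

Recall the correspondence of Latimer and MacDuffee \cite{LM}. A matrix in $\GL_n(\Z)$ whose characteristic polynomial is the $q$-th cyclotomic polynomial makes $\Z^n$ an invertible $\OO$-module. In this way the conjugacy classes of the cyclic subgroups $P$ generated by such matrices correspond to the Galois orbits in $\Cl(K)$. The normalizer $N(P)$ is an extension of the Galois stabilizer of the ideal class by the centralizer $\OO^\times$. We call $P$ \emph{generic} if the class is generic, that is, if $N(P)=\OO^\times$.

The fixed locus $\Omega_n^P$ is isomorphic to $\R_{>0}^{n/2}$. By Dirichlet's unit theorem,
\begin{equation}\label{torus}
Z_P:=\Omega_n^P/\OO^\times\cong\R\times(S^1)^{n/2-1},
\end{equation}
where the factor $\R$ corresponds to rescaling.

\subsection{The group $\pi_2(L_g)$}

\begin{thm}\label{pi2}
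Let $g\geq4$ and let $p$ be a prime. The group $\pi_2(L_g)$ is finite, and:
\begin{enumerate}[(i)]
\item $\pi_2(L_g)_{(p)}=0$ unless $g=\varphi(q)$ for a power $q$ of $p$;
\item if $g=\varphi(q)$ for a power $q$ of $p$, then $\pi_2(L_g)$ surjects onto $(\Z/p)^{f(q)}$;
\item if $g=p-1$, then $\pi_2(L_g)_{(p)}\cong(\Z/p)^{f(p)}$.
\end{enumerate}
\end{thm}
\begin{proof}
By Lemma \ref{basic}, we have $\pi_2(L_g)=\LL_{g,3}(\Z)=\HH_{g,3}(\Z)$. This group is finitely generated. Finiteness and (i) follow from Theorem \ref{lower}.

Suppose now that $g=\varphi(q)$. Proposition \ref{smith}(ii), with $r=1$, identifies $\pi_2(L_g)_{(p)}$ with the first homology group of the complex
$$E^1_{*,1}=\bigoplus_\sigma(G_\sigma^{\rm ab})_{(p)}.$$
Its differential is induced by the inclusions of stabilizers.

Let $P$ be generic, let $Q\in\Omega_g^P$, and let $A$ be the stabilizer of $Q$ in $\GL_g(\Z)$. The normalizer $N_A(P)$ is a finite subgroup of $\OO^\times$, so it equals $\pm P$. A proper subgroup of a finite $p$-group is properly contained in its normalizer, so $P$ is a Sylow subgroup of $A$. (If $p=2$, note that $-1\in P$.) Moreover $P$ is central in $N_A(P)$. Burnside's transfer theorem then gives
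\begin{equation}\label{burnside}
P\stackrel{\cong}{\longrightarrow}(A^{\rm ab})_{(p)}.
\end{equation}
Since Sylow subgroups are conjugate, $Z_P$ embeds as a closed subcomplex of $X_g$. For the same reason, non-conjugate generic subgroups give disjoint subcomplexes.

By (\ref{burnside}), the cells contained in $Z_P$ span a subcomplex $C_*(Z_P;P)$ of $E^1_{*,1}$. Define a map
$$\pi_P:E^1_{*,1}\to C_*(Z_P;P/P^p)$$
to be the natural projection on these cells, and zero on all other cells. We check that $\pi_P$ is a chain map. Let $\sigma$ be a cell outside $Z_P$ with a face $\sigma'$ in $Z_P$. The subgroup $G_\sigma\subset G_{\sigma'}$ contains no conjugate of $P$. Its Sylow subgroups are therefore conjugate in $G_{\sigma'}$ to proper subgroups of the cyclic group $P$. So $G_\sigma$ has trivial image in $P/P^p$, as required.

By (\ref{torus}) we have $\BM_1(Z_P;P)=P$. Letting $P$ run over the conjugacy classes of generic subgroups, we obtain maps
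$$\bigoplus_PP\longrightarrow E^2_{1,1}\longrightarrow\bigoplus_PP/P^p$$
whose composition is the natural surjection. This proves (ii).

Finally let $g=p-1$. By Minkowski's bound, $p^2$ does not divide the order of a finite subgroup of $\GL_g(\Z)$. If a stabilizer $A$ has a Sylow subgroup $P$ of order $p$, then $(A^{\rm ab})_{(p)}$ is the group of coinvariants $P_{N_A(P)}$. Hence $E^1_{*,1}$ is a direct sum over all conjugacy classes of subgroups $P$ of order $p$. The summand for $P$ computes the Borel--Moore homology of the orbifold $\Omega_g^P/N(P)$ with coefficients in $P$.

This orbifold is the product of $\R$ with a compact connected orbifold. So the summand contributes $P_{N(P)}$ in degree one. This group is $\Z/p$ if $P$ is generic, and zero otherwise, which proves (iii).
\end{proof}

From Theorem \ref{pi2} and Lemma \ref{many} we get the following

\begin{cor}\label{pi2-cor}
For large $g$, we have $\conn(L_g)=1$ if and only if $g=\varphi(q)$ for a prime power $q$. In this case $\pi_2(L_g)$ needs at least $g^{g/4-o(g)}$ generators.
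\end{cor}

\begin{example}
The class group of $\Q(\zeta_{37})$ has order $37$. The Galois group acts on it through the fifth power of the Teichm\"uller character, which is faithful. Hence $f(37)=1$ and $\pi_2(L_{36})_{(37)}\cong\Z/37$.
\end{example}

\section{Products and the upper bound}

\subsection{A Hopf algebra}

In this subsection the coefficients lie in an arbitrary field, which we omit from the notation.

We recall the canonical filtration of a Euclidean lattice $\Lambda$ of rank $g$, due to Stuhler and Grayson (see \cite{Gra}). Consider the points $({\rm rank}\,\Lambda',\log{\rm covol}\,\Lambda')$, as $\Lambda'$ runs over the sublattices of $\Lambda$. Their lower convex hull is a polygon. Its slopes $\mu_1\leq\dots\leq\mu_g$ are continuous functions on $X_g$, and they have the following properties.
\begin{enumerate}[(a)]
\item If $\mu_a<\mu_{a+1}$, there is a unique sublattice $\Lambda_a$ of rank $a$ with minimal covolume. It is primitive. The slopes of $\Lambda_a$ are $\mu_1,\dots,\mu_a$, and those of $\Lambda/\Lambda_a$ are $\mu_{a+1},\dots,\mu_g$.
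\item Conversely, let $\Lambda'$ be a primitive sublattice of rank $a$ whose slopes are all smaller than those of $\Lambda/\Lambda'$. Then $\mu_a<\mu_{a+1}$ and $\Lambda'=\Lambda_a$.
\item The slopes of an orthogonal sum are the union of the slopes of the summands. The filtration by slopes is the sum of the two filtrations.
\item Rescaling the metric translates all the slopes by the same amount.
\end{enumerate}

\begin{constr}
Let $\mathbf a=(a_1,\dots,a_m)$ be positive integers with sum $g$. Let $U_{\mathbf a}\subset X_g$ be the open set where the polygon has a vertex at each partial sum of the $a_i$. Let $V_{\mathbf a}\subset\prod X_{a_i}$ be the open set where, for every $i$, the slopes of the $i$-th lattice are smaller than those of the next one. Taking successive quotients defines a continuous map
$$\pi_{\mathbf a}:U_{\mathbf a}\to V_{\mathbf a}.$$
This map is proper. Indeed, by (b), the preimage of a point consists of all iterated extensions of the given lattices, and the extensions of one Euclidean lattice by another are parametrized by a compact torus.

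Rescaling gives $\prod X_{a_i}=T\times\R^m$, where $T$ parametrizes tuples of lattices of covolume one. By (d), the set $V_{\mathbf a}$ meets each fiber $\R^m$ in a non-empty open convex set. By proper base change, the restriction
\begin{equation}\label{restr}
\BM_*\Big(\prod X_{a_i}\Big)\to\BM_*(V_{\mathbf a})
\end{equation}
is an isomorphism. For $z\in\BM_*(X_g)$, we define $\delta_{\mathbf a}(z)\in\bigotimes\BM_*(X_{a_i})$ by
$$\delta_{\mathbf a}(z)|_{V_{\mathbf a}}=(\pi_{\mathbf a})_*(z|_{U_{\mathbf a}}).$$
Entries $a_i=0$ are allowed, and are ignored. Finally we set $\delta:=\sum_{a+b=g}\delta_{a,b}$.
\end{constr}

\begin{prop}\label{hopf}
The coproduct $\delta$ makes $\HH$ a connected, graded commutative Hopf algebra. The algebra $\LL=\HH/\epsilon\HH$ is a quotient Hopf algebra.
\end{prop}
\begin{proof}
We use the injectivity of (\ref{restr}), and the fact that proper push-forward commutes with restriction to open sets.

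By (a) and (b), both $(\delta_{a,b}\otimes1)\delta_{a+b,c}(z)$ and $(1\otimes\delta_{b,c})\delta_{a,b+c}(z)$ restrict on $V_{a,b,c}$ to $(\pi_{a,b,c})_*(z|_{U_{a,b,c}})$. So $\delta$ is coassociative.

By (c), the preimage of $U_{c,d}$ under the orthogonal sum $X_g\times X_{g'}\to X_{g+g'}$ is a disjoint union of open sets. They are indexed by the decompositions $g=a+b$ and $g'=a'+b'$ with $a+a'=c$. The open set corresponding to a given decomposition is the preimage of $V_{c,d}$ under the composition
$$U_{a,b}\times U_{a',b'}\to X_a\times X_b\times X_{a'}\times X_{b'}\to X_{a+a'}\times X_{b+b'}.$$
Hence $\delta_{c,d}(zz')$ and the $(c,d)$-component of $\delta(z)\delta(z')$ have the same restriction to $V_{c,d}$. So $\delta$ is multiplicative.

The algebra $\HH$ is connected for the grading by rank, so it has an antipode. The last assertion holds because $\epsilon$ is primitive.
\end{proof}

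We will use the following theorem of Milnor and Moore (\cite[Thm.~4.4]{MM}).

\begin{fact}\label{MM}
A connected graded Hopf algebra $\LL$ over a field is a free module over every Hopf subalgebra $B$. Any homogeneous lift of a basis of $\LL/B_+\LL$ is a $B$-basis, where $B_+$ is the augmentation ideal.
\end{fact}

\subsection{The upper bound}

The next lemma is known (see \cite{BCGP}). We include a short proof.

\begin{lemma}\label{rational}
$\LL_{b,2b}(\Q)\neq0$ for every $b\geq5$.
\end{lemma}
\begin{proof}
The group $\LL_{b,2b}(\Q)$ is non-zero for $b=3,5,6,7$, by the computations in \cite{BBCMMW}. A non-zero element $w\in\LL_{3,6}(\Q)$ is primitive, since $\LL$ vanishes in ranks $1$ and $2$. It therefore generates a polynomial Hopf subalgebra. By Fact \ref{MM}, multiplication by $w$ is injective, and the lemma follows.
\end{proof}

By Lemma \ref{many}, we can fix $q_0\geq20$ such that $f(q)\geq q$ for all prime powers $q\geq q_0$. For a prime $p$, let $j_p$ be the least exponent with $p^{j_p}\geq q_0$, and set $n_p=\varphi(p^{j_p})$. Note that $n_p\geq10$.

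\begin{prop}\label{upper}
There is an absolute constant $C$ such that, for every $g\geq5$ and every prime $p$,
$$\widetilde H_i(L_g;\F_p)\neq0\quad\text{for some } i\leq3\,r_p(g-5)+C.$$
If $g-5\geq n_p$, then $H_i(L_g;\Z)$ has $p$-torsion for the same $i$.
\end{prop}
\begin{proof}
Let $g-5=\sum a_j\varphi(p^j)$ be the greedy expansion (\ref{greedy}). Put
$$m=\sum_{j\geq j_p}a_j,\qquad b=5+\sum_{j<j_p}a_j\varphi(p^j),$$
so that $5\leq b\leq n_p+4$. We work in the Hopf algebra $\LL=\LL(\F_p)$.

For $j\geq j_p$ we have $a_j<p\leq f(p^j)$. By Theorem \ref{pi2}(ii), we can choose $a_j$ linearly independent elements of $\LL_{\varphi(p^j),3}$ which are reductions of integral torsion classes. Let $x_1,\dots,x_m$ be all the chosen elements.

By Lemma \ref{basic}(i), $\LL$ has no non-zero elements of positive rank and degree at most $2$. So the $x_i$ are primitive, and they generate a Hopf subalgebra $B$. The product $x=x_1\cdots x_m$ is non-zero. Indeed, if $m\geq 1$, the component of its iterated coproduct in $\LL_+^{\otimes m}$ is
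$$\sum_{\tau\in S_m}\pm\,x_{\tau(1)}\otimes\dots\otimes x_{\tau(m)}\neq0.$$

By Lemma \ref{rational}, there is a non-zero $y\in\LL_{b,2b}$ which is the reduction of an integral class. We claim that $y\notin B_+\LL$. Otherwise $b\geq n_p$ and $y=\sum x_iy_i$, with each $y_i$ of rank at most $4$. Since $\dim A_4^{\rm tr}=10$, this forces $2b\leq13$. That contradicts $b\geq n_p\geq10$.

By Fact \ref{MM}, the element $y$ belongs to a $B$-basis of $\LL$. Hence
$$0\neq xy\in\LL_{g,3m+2b}=\widetilde H_{3m+2b-1}(L_g;\F_p).$$
If $p\geq q_0$, then $j_p=1$ and $b=5+a_0$, so $3m+2b\leq3r_p(g-5)+10$. If $p<q_0$, then $b\leq q_0^2+4$ and $m\leq r_p(g-5)$. This proves the first assertion.

If $g-5\geq n_p$, then $m\geq1$. In this case $xy$ is the non-zero reduction modulo $p$ of an integral torsion class, which proves the second assertion.
\end{proof}

Combining Theorem \ref{lower} and Proposition \ref{upper}, we obtain our main result.

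\begin{thm}\label{main}
There is an absolute constant $C$ such that, for all $g\geq5$,
$$r(g)\leq\conn(L_g)\leq3\,r(g-5)+C.$$
\end{thm}

\begin{cor}\label{main-cor}
\noindent
\begin{enumerate}[(i)]
\item $\conn(L_g)\leq3\log_2g+C$ for all $g\geq5$.
\item If $\psi(g)\to\infty$, then $\conn(L_g)\geq\log g/(\psi(g)\log\log g)$ on a set of density one. In particular, $\conn(L_g)=(\log g)^{1+o(1)}$ on a set of density one.
\item For large $g$, the group $H_*(L_g;\Z)$ has $p$-torsion for every prime $p\leq g-4$.
\end{enumerate}
\end{cor}
\begin{proof}
Part (i) follows from $r(g-5)\leq r_2(g-5)\leq\log_2g$. Part (ii) follows from (i), the inequality $r(g)\geq s(g)/2$ and Lemma \ref{count}. For (iii), apply Proposition \ref{upper}, noting that $n_p=p-1$ if $p\geq q_0$, and $n_p\leq q_0^2$ otherwise.
\end{proof}

\section{The moduli space $\Mgt$}

\subsection{Vanishing in low degree}

Let $g\geq3$. The locus in $\Delta_g$ of tropical curves with non-zero total weight is contractible (see \cite{CGP2}). Its complement in $\Mgt$ is $CV_g/\Out(F_g)$. Here $CV_g$ is the Outer space of \cite{CV}, with separating edges allowed and with no normalization of the total length. Therefore
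\begin{equation}\label{outer}
\widetilde H_{k-1}(\Delta_g)\cong\BM_k(CV_g/\Out(F_g)).
\end{equation}
The kernel $\Gamma'$ of $\Out(F_g)\to\GL_g(\Z/3)$ is torsion-free. In this section we apply \ref{quot} to
$$Y=CV_g/\Gamma',\qquad G=\Out(F_g)/\Gamma'.$$
The stabilizers are the isometry groups of the metric graphs.

\begin{thm}\label{curves-low}
For $g\geq3$, the space $\Delta_g$ is $\lfloor s(g-1)/2\rfloor$-connected. In particular, if $\psi(g)\to\infty$, then $\conn(\Delta_g)\geq\log g/(\psi(g)\log\log g)$ on a set of density one.
\end{thm}
\begin{proof}
Let $P\subset G$ be a $p$-subgroup. The locus $Y^P$ is a union of open cells, each consisting of the invariant metrics on a graph of genus $g$ with an action of $P$. The dimension of such a cell is the number $e$ of orbits of edges.

Since the graph is connected, there are at most $e+1$ orbits of vertices. The size of every orbit is a power of $p$, and $g-1$ is the number of edges minus the number of vertices. Thus $s(g-1)\leq2e+1$, that is, $e\geq\lfloor s(g-1)/2\rfloor$. If $P$ is trivial, then $e\geq g$.

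So Proposition \ref{smith}(i) applies at every prime, with $r=\lfloor s(g-1)/2\rfloor$ and $d=g$. Note that $r+1\leq g-1$. By (\ref{outer}), we get $\widetilde H_i(\Delta_g)=0$ for $i\leq r$. Since $\Delta_g$ is simply connected by \cite{ACP}, it is $r$-connected. The last assertion follows from Lemma \ref{count}.
\end{proof}

\subsection{Torsion in degree six}

\begin{thm}\label{curves-tors}
Let $p\geq11$ be a prime. Then $(\Z/p)^{\lfloor(p-5)/6\rfloor}$ is a direct summand of $H_6(\Delta_{p+1};\Z)$. In particular $\conn(\Delta_{p+1})\leq5$.
\end{thm}
\begin{proof}
Let $g=p+1$. The isometry group of a graph in $CV_g$ embeds in $\GL_g(\Z)$. Since $2(p-1)>g$, Minkowski's bound shows that its order is not divisible by $p^2$.

For a closed $G$-subcomplex $T\subset Y$, consider the natural map from the complex computing $H_*(G;C_*(T))_{(p)}$ to the coinvariants $(C_*(T)_G)_{(p)}$. Let $D(T)$ be its homotopy fiber. The homology of $D(T)$ is computed by the rows $j\geq1$ of the spectral sequence (\ref{ss}) for $T$. For $T=Y$, the abutment of (\ref{ss}) vanishes in degrees $<g$. Since $g>7$, we get
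$$H_6(\Delta_g)_{(p)}=\BM_7(Y/G)_{(p)}\cong H_6(D(Y))\cong H_6(D(Y^s)),$$
where $Y^s$ is the locus of graphs that have an isometry of order $p$.

Let $Y'\subset Y^s$ be the locus where such an isometry acts freely. By Sylow's theorem, this does not depend on the choice of the isometry. Collapsing an invariant forest preserves the existence of a fixed point. It also preserves the absence of a fixed point, because an invariant tree contains one. So $Y'$ is open and closed in $Y^s$, and $D(Y')$ is a direct summand of $D(Y^s)$. It remains to compute $H_6(D(Y'))$.

A graph in $Y'$ is a connected $\Z/p$-cover of a metric graph $\Gamma$ of genus $2$. So $Y'/G$ is the space of pairs $(\Gamma,\ell)$, where $\ell$ is a line in $H^1(\Gamma;\F_p)$. The normalizer of $\Z/p$ in the isometry group of the cover is an extension of ${\rm Aut}(\Gamma,\ell)$ by $\Z/p$. The group ${\rm Aut}(\Gamma,\ell)$ has order prime to $p$.

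For $j\geq1$, it follows that the $p$-part of the $j$-th homology of the isometry group is $H_j(\Z/p)_{{\rm Aut}(\Gamma,\ell)}$ (see \cite[Sec.~III.10]{Bro}). An automorphism that acts on $\Z/p$ by the scalar $c$ acts on $H_{2i-1}(\Z/p)=\Z/p$ by $c^i$. Hence the $j$-th row of $E^2$ for $Y'$ is the homology of the complex
$$\bigoplus_{(\Gamma,\ell)}\big(\det\Z^{E(\Gamma)}\otimes H_j(\Z/p)\big)_{{\rm Aut}(\Gamma,\ell)}.$$
Here $(\Gamma,\ell)$ runs over the combinatorial types, the degree is $|E(\Gamma)|$, and the differential collapses edges that are not loops.

The graph $\Gamma$ is a rose, a dumbbell or a theta graph. Collapsing the bridge gives a bijection from dumbbell types to rose types. It preserves the automorphism groups and their actions on the coefficients. These types therefore span an acyclic subcomplex. So $E^2$ is concentrated in the column $i=3$, where it is given by the theta types. In particular $H_6(D(Y'))=E^2_{3,3}$.

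The theta graph has automorphism group $S_3\times\Z/2$. The second factor fixes the edges and acts by $-1$ on $H^1$, so it acts trivially on $\det\Z^{E(\Gamma)}\otimes H_3(\Z/p)$. Consider the stabilizer of $\ell$ in $S_3$.
\begin{itemize}
\item Six lines are fixed by a transposition. It acts on the coefficients by $-1$, so these lines contribute zero.
\item If $p\equiv1\pmod 3$, two further lines are fixed by a $3$-cycle. It acts on the coefficients by a primitive cube root of unity, so these lines also contribute zero.
\item The remaining lines form $\lfloor(p-5)/6\rfloor$ free orbits. Each orbit contributes one copy of $\Z/p$.
\end{itemize}
Hence $H_6(D(Y'))\cong(\Z/p)^{\lfloor(p-5)/6\rfloor}$, which concludes the proof.
\end{proof}

\section{Open questions}

\begin{enumerate}
\item Is $\conn(\Delta_g)=O(\log g)$? The proof of Proposition \ref{upper} uses the orthogonal sum of lattices, and we do not know a substitute for it on $\Delta_g$.

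\item Can $r(g-5)$ be replaced by $r(g)$ in Theorem \ref{main}, at the cost of a larger factor? The shift comes from Lemma \ref{rational}, which fails for $b=1,2,4$.

\item For typical $g$, Corollary \ref{main-cor} leaves a gap of about $\log\log g$. Is the typical size of $\conn(L_g)$ equal to $\log g/\log\log g$? By Theorem \ref{main}, this is a question about the function $r$ alone.

\item Let $q$ be a proper power of $p$. What do the non-generic ideal classes contribute to $\pi_2(L_{\varphi(q)})_{(p)}$?

\item What is the connectivity of the link of the tropical Schottky locus $A_g^{\rm cogr}$ of \cite{BMV}? Which torsion classes of $L_g$ come from it?
\end{enumerate}

\end{document}
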